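\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bU}{\mathbf{U}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
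\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ch}{CC}
\DeclareMathOperator{\AC}{AC}

\title[Associated cycles of unipotent Arthur packets]{Associated cycles of unipotent Arthur packets, by restriction from the complex group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a complex simple group and let $\OO^\vee$ be an even nilpotent orbit for its dual. For every real form of $G$, we compute the associated cycle of every unipotent Arthur packet attached to $\OO^\vee$. The answer is a duality between the real forms of two nilpotent orbits, governed by Lusztig's canonical quotient. It decides which packets are empty and shows that their stable characters involve no signs. Under a surjectivity condition on centralizers, it parametrizes their members by representations of a finite group, as Barbasch and Vogan did for complex groups. The proof combines a Lefschetz formula for restriction from $G$ to a real form with Vogan duality and Hodge theory.
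\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected simple complex algebraic group and let $G_\RR$ be a real form with Cartan involution $\theta$. Put $K=G^\theta$ and $\fp^*=(\fg/\fk)^*$. An even nilpotent orbit $\OO^\vee$ for the dual group determines a nilpotent orbit $\OO\subset\fg^*$, a maximal ideal $I\subset U(\fg)$, and a finite group $\Gamma$, Lusztig's canonical quotient. Irreducible representations annihilated by $I$ are called \emph{special unipotent}. For the complex group they are indexed by the irreducible representations of $\Gamma$ \cite{BV}. For $G_\RR$ they are arranged in Arthur packets $\Pi_\psi$, in which each member $\pi$ has a positive multiplicity $m_\psi(\pi)$ \cite{ABV}. The definition uses characteristic cycles on the dual side. It does not reveal which $K$-orbits support the members of a packet, or even whether the packet has any members.

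Mason-Brown \cite{MB} proposed to study such representations by restricting from $G$ to $G_\RR$, using $\fk$-homology. We follow this proposal with one change: on the level of coherent sheaves, we replace the Euler characteristic of his functors by the trace of an involution. This turns out to compute the associated cycles of all the packets.

A $K$-orbit $\OO_K\subset\OO\cap\fp^*$ and a parameter $\psi$ are both described by an involution sending a nilpotent element to its negative. After a choice of base point, they determine conjugacy classes $\gamma(\OO_K)$ and $\gamma(\psi)$ in $\Gamma$. Our main result, Theorem \ref{thm:main}, is the identity
\begin{equation}\label{eq:main}
\sum_{\pi\in\Pi_\psi} m_\psi(\pi)\,\AC(\pi)\;=\;|Z_\Gamma(\gamma(\psi))|\sum_{\gamma(\OO_K)=\gamma(\psi)}[\overline{\OO}_K],
\end{equation}
where $\AC$ is the associated cycle. It holds for every real form, classical or exceptional. For $\OO^\vee=0$ it says that a tempered packet has exactly one generic member for each Whittaker datum (cf.\ \cite{Sh}).

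To our knowledge, no formula of this kind was known for general $\OO^\vee$. For classical groups, the special unipotent representations and their associated cycles are obtained recursively in \cite{BMSZ}, and the signs in the stable characters are identified with Arthur's in \cite{AAM}. Under restrictions on the orbit, the representations are classified by quantization in \cite{LY} and \cite{Yu}. Unitarity of all Arthur packets, and an upper bound for their wave front sets, are proved in \cite{AIMV}. Assem \cite{As} conjectured, over $p$-adic fields, that the canonical quotient organizes stable nilpotent orbital integrals, and Kottwitz \cite{Ko} counted such integrals over $\RR$.

Section \ref{sec:sheaves} proves a fixed point formula for $\cD$-modules. Section \ref{sec:restriction} uses it to compute associated cycles for $G_\RR$ from twisted representations of $G$. Together with Vogan duality, this gives a version of \eqref{eq:main} with signs. Section \ref{sec:signs} shows, using unitarity and the Hodge filtration, that the signs cause no cancellation. We prove \eqref{eq:main} in Section \ref{sec:packets} and deduce a parametrization of the packets in Section \ref{sec:consequences}.

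Like the main theorems of \cite{BV}, our results assume that $\OO^\vee$ is even, which means that the infinitesimal character is integral. Also, when $\Gamma$ has a center, the base point for $\gamma(\OO_K)$ is specified by one distinguished packet and not by a closed formula.

\section{Fixed points and coherent sheaves}\label{sec:sheaves}

Let $\cG$ be a coherent sheaf equivariant for an algebraic group $H$. Let $y$ be a point near which the support of $\cG$ lies in $H\cdot y$. Filter $\cG$ by powers of the ideal of $\overline{H\cdot y}$ and add up the fibers of the subquotients at $y$. The result $\cG_y$ is a semisimplified representation of the stabilizer. It is additive in $\cG$, and its dimension is the multiplicity of $\cG$ along the orbit.

For a module $M$ with a good filtration, write $M_y=(\gr M)_y$. For a Harish-Chandra module this is the isotropy representation of \cite{V91}, so $\dim M_e$ is the coefficient of $\overline{K\cdot e}$ in $\AC(M)$. For a Harish-Chandra bimodule $B$ over $U=U(\fg)$, we abbreviate $B_{(e,-e)}$ to $B_e$. Let $A(\OO)$ be the component group of the stabilizer of $e\in\OO$ in the adjoint group $G_{ad}$. It is a product of symmetric groups.

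\begin{lemma}\label{lem:tensor}
Let $J\subset U$ be a primitive ideal such that $U/J$ has associated variety $\overline{\OO}$ and multiplicity one. Let $e\in\OO$.
\begin{itemize}
\item[(i)] There is a quotient $\Gamma_J$ of $A(\OO)$ such that $B\mapsto B_e$ is a bijection from the irreducible $G_{ad}$-equivariant Harish-Chandra $U/J$-bimodules with support $\overline\OO$ to the irreducible representations of $\Gamma_J$.
\item[(ii)] Let $B$ be a Harish-Chandra bimodule with $BJ=0$, and $M$ a Harish-Chandra module or bimodule with $JM=0$. Then $(B\otimes_{U/J}M)_e=B_e\otimes M_e$, and the higher $\mathrm{Tor}$ groups vanish at $e$.
\end{itemize}
\end{lemma}

\begin{proof}
The quotient of the $W$-algebra attached to $J$ is $\CC$. By \cite[Theorem 1.3.1]{Lo}, the bimodules modulo those of smaller support therefore form a full tensor subcategory of $\mathrm{Rep}\,A(\OO)$, closed under subquotients. This is (i). For (ii), $\gr(U/J)$ is reduced along $\OO$, so the equivariant module $\gr B$ is locally free over it there. Hence the spectral sequence for $\mathrm{Tor}$ is concentrated in degree $0$ over $\OO$.
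\end{proof}

Now let $\iota$ be an involution of a quasi-projective variety $S$, and write $\mathsf K$ for the Grothendieck group of coherent sheaves. By the localization theorem \cite{BFQ}, there is a unique homomorphism
$$\Lambda:\mathsf K^\iota(S)\to \mathsf K(S^\iota)\otimes\QQ$$
with $\Lambda(\cG\otimes\mathrm{sgn})=-\Lambda(\cG)$ and with $\Lambda(\cG)=[\cG^+]-[\cG^-]$ for sheaves on $S^\iota$. It commutes with proper pushforward, with restriction to open sets, and with twisting by line bundles. If $S$ is smooth and $\cG$ is a vector bundle, then near a fixed point $y$ at which $S^\iota$ has codimension $c$,
\begin{equation}\label{eq:rank}
\operatorname{rank}\Lambda(\cG)=2^{-c}\tr(\iota,\cG_y).
\end{equation}
For $S=\fg^*$ and $\iota=-\theta$ we have $S^\iota=\fp^*$. In that case $\Lambda$ is, up to a unit, the supertrace of $\iota$ on the functors $L_iR$ of \cite{MB}.

For a regular holonomic $\cD$-module $\cM$, let $\chi(\cM)$ be the Euler characteristic of the stalks of the corresponding perverse sheaf. The characteristic cycle of a constructible function is defined by $\Ch(\chi(\cM))=\Ch(\cM)$. If $\cN$ is $\iota$-equivariant, let $f_\cN$ be the supertrace of $\iota$ on these stalks, a function on the fixed locus. The next result is a coherent analogue of the fixed point formula in \cite[Chapter 25]{ABV}.

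\begin{prop}\label{prop:lefschetz}
Let $\iota$ be an involution of a smooth variety $Z$, whose fixed locus $F$ is connected of codimension $c$. Let $\cN$ be an $\iota$-equivariant regular holonomic $\cD_Z$-module with characteristic variety $S$. Then $S^\iota\subset T^*F$ has dimension at most $\dim F$. The cycle of $\Lambda(\gr\cN)$ in that dimension is $\pm2^{-c}\Ch(f_\cN)$, with a sign depending only on $c$.
\end{prop}

\begin{proof}
The dimension bound holds because $S^\iota$ is isotropic. Both cycles are additive and local on $F$. We may therefore assume that $F$ is cut out by functions $t$ with $\iota t=-t$. The kernel and cokernel of $\cN\to\cN[t^{-1}]$ are supported on $t=0$. Applying this to each $t$ in turn leaves two cases.

Suppose first that $\cN$ is the direct image of a module $\cM$ on $F$, on which we may assume $\iota$ acts trivially. Then $\gr\cN$ is the pullback of $\gr\cM$, twisted by the determinant of the normal bundle, along $T^*Z|_F\to T^*F$. This is a vector bundle of rank $c$ on which $\iota$ acts by $-1$. So the cycle of $\Lambda(\gr\cN)$ is $\pm2^{-c}\Ch(\cM)$, while $f_\cN=\chi(\cM)$.

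Suppose next that some $t$ acts invertibly on $\cN$. A stalk at a point of $F$ is then the cohomology of a small ball with the locus $t=0$ removed. There $\iota$ acts freely, so $f_\cN=0$.

It remains to show that $\Lambda(\gr\cN)=0$ in this case. Choose an invariant coherent subsheaf $\cN_0$ generating $\cN$, and put $\cL=\cD_Z[s]\,\cN_0t^s$, with $\iota(nt^s)=\iota(n)t^s$. For all integers $k\ll0$, the map $nt^s\mapsto t^kn$ is an equivariant isomorphism
$$\cL/(s-k)\cL\simeq\cN\otimes\mathrm{sgn}^k.$$
Filter $\cL$ with $s$ in degree one. The support of $\gr\cL$ meets $s=0$ in $S$ \cite[\S\S2--3]{Gi}. Since $s-k$ is injective on $\cL$, the class of $\gr(\cL/(s-k)\cL)$ in $\mathsf K^\iota(S)$ is the cokernel minus the kernel of $s$ on $\gr\cL$. This does not depend on $k$. Hence $[\gr\cN]=[\gr\cN\otimes\mathrm{sgn}]$, and $\Lambda(\gr\cN)=0$.
\end{proof}

\section{Restriction of twisted representations}\label{sec:restriction}

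Let $\cB$ be the flag variety, $W$ the Weyl group, and $\delta$ the diagram automorphism underlying $\theta$. Define an involution of $\cB\times\cB$, and of $\fg\times\fg$, by
$$\iota(a,b)=(\theta b,\theta a).$$
We identify its fixed locus in $\cB\times\cB$ with $\cB$. The $G$-orbit indexed by $w\in W$ is $\iota$-stable exactly when $w$ lies in $\bI=\{w\mid\delta(w)=w^{-1}\}$. Let $1_w$ be the characteristic function of its intersection with the fixed locus. The $K$-orbits in this intersection are said to lie over $w$.

Let $\cN_w$ be the irreducible $\cD$-module attached to the orbit. For $w\in\bI$ it inherits an $\iota$-equivariant structure from the constant sheaf. By \cite{LV},
$$f_w:=(-1)^{\ell(w)+\dim\cB}f_{\cN_w}=\sum_{y\in\bI}P^\sigma_{y,w}(1)\,1_y,$$
where $P^\sigma_{y,w}$ are the twisted Kazhdan--Lusztig polynomials.

For an integral weight $\mu$, let $L_\mu$ be the line bundle on $\cB$ of weight $\mu-\rho$. Given $\cD$-modules $\cM$ on $\cB$ and $\cN$ on $\cB\times\cB$, put
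$$M(\mu)=\sum_i(-1)^iH^i(\cM\otimes L_\mu),\qquad X(\mu)=\sum_i(-1)^iH^i\bigl(\cN\otimes(L_\mu\boxtimes\theta^*L_\mu)\bigr).$$
If $\cN$ is $\iota$-equivariant, then $\iota$ acts on $X(\mu)$. A linear combination of irreducible $\cD$-modules \emph{lies over} $\overline\OO$ if the moment map sends all their characteristic varieties into $\overline\OO$ (in each factor, on $\cB\times\cB$). In this section $\OO$ is any nilpotent orbit. Put $n=\frac12\dim\OO$ and $d=\dim\cB-n$.

\begin{theorem}\label{thm:restriction}
Let $\cN$ be a linear combination of the $\cN_w$ with $w\in\bI$. Let $\cM$ be a linear combination of irreducible $\cD$-modules on $\cB$, equivariant for a finite cover of $K$. Suppose that both lie over $\overline\OO$ and that $\chi(\cM)=f_\cN$. Then for all $e\in\OO\cap\fp^*$ and all integral $\mu$,
\begin{equation}\label{eq:restriction}
\dim M(\mu)_e=\pm\tr(\iota,X(\mu)_e),
\end{equation}
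with a sign depending only on $G$.
\end{theorem}

The hypothesis $\chi(\cM)=f_\cN$ is a geometric form of Shintani's character identity for base change (cf.\ \cite{Cl}). We need one lemma before the proof.

\begin{lemma}\label{lem:homogeneous}
Let $q(\mu)$ be either side of \eqref{eq:restriction}. If $q$ is a polynomial, then it has no terms of degree less than $d$.
\end{lemma}

\begin{proof}
The projective endofunctors of a regular integral block have Grothendieck ring $\ZZ[W]$ \cite{BG}. If $\vartheta$ has class $\sum a_ww$, then
\begin{equation}\label{eq:coherent}
\vartheta Y(\mu)=\sum_w a_wY(w\mu)
\end{equation}
for every coherent family $Y$ and every dominant regular $\mu$.

Let $\mathfrak a\subset\QQ[W]$ be the ideal spanned by those indecomposable $\vartheta$ which kill every module whose annihilator has associated variety in $\overline\OO$. An irreducible $W$-module killed by $\mathfrak a$ belongs to the family of a special orbit in $\overline\OO$. So it does not occur among the polynomials of degree less than $d$ \cite{Jo,BV83}. It therefore suffices to show that $\mathfrak a q=0$. For the left side of \eqref{eq:restriction}, this is immediate from \eqref{eq:coherent}.

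For the right side, work in the rational Grothendieck group of $\iota$-equivariant Harish-Chandra modules for $\fg\times\fg$, modulo the relations $[X\otimes\mathrm{sgn}]=-[X]$. A sum of two modules interchanged by $\iota$ is zero in this group. Let $\vartheta^{[2]}$ apply $\vartheta$ in the first factor and its $\theta$-twist in the second. Then $\vartheta\mapsto\vartheta^{[2]}$ is multiplicative. It is also additive, since the cross terms are interchanged by $\iota$.

For the same reason, a finite-dimensional module $E$ satisfies
$$(E\boxtimes E^\theta)\otimes X(\mu)=\sum_\nu X(\mu+\nu),$$
summed over the weights $\nu$ of $E$. Projecting to infinitesimal characters gives \eqref{eq:coherent} for $\vartheta^{[2]}$ and $X$ when $\vartheta$ is a wall-crossing functor. These functors generate $\QQ[W]$, so the same holds for all $\vartheta$. If $\vartheta\in\mathfrak a$, then $\vartheta^{[2]}X(\mu)=0$. Hence $\mathfrak aq=0$.
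\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:restriction}]
Let $C=\Ch(\cM)$. The class of $\gr M(\mu)$ is the pushforward of $\gr\cM\otimes L_\mu$ along the moment map. The orbit $K\cdot e$ has dimension $n$, so the fiber of $C$ over it has dimension at most $d$. Thus $\dim M(\mu)_e$ is a polynomial of degree at most $d$. Its part of degree $d$ is the intersection number $p(\mu)$ of that fiber with $c_1(\mu)^d/d!$.

Now apply $\Lambda$ to the corresponding description of $\gr X(\mu)$. The fixed locus in $\OO$ is $\OO\cap\fp^*$, which has codimension $n$. The line bundle restricts to $L_\mu^2$ on the fixed locus. By \eqref{eq:rank}, the number $2^{-n}\tr(\iota,X(\mu)_e)$ is the multiplicity along $K\cdot e$ of the pushforward of $\Lambda(\gr\cN)\otimes L_\mu^2$.

By Proposition \ref{prop:lefschetz}, the top cycle of $\Lambda(\gr\cN)$ is $\pm2^{-n-d}C$. So this multiplicity is a polynomial of degree at most $d$, whose part of degree $d$ is $\pm2^{-n-d}p(2\mu)=\pm2^{-n}p(\mu)$. By Lemma \ref{lem:homogeneous}, neither side of \eqref{eq:restriction} has lower terms.
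\end{proof}

\section{Lengths of unipotent representations}\label{sec:signs}

From now on, fix $\varphi:SL_2\to G^\vee$ with even nilpotent element $e^\vee\in\OO^\vee$ and semisimple element $h^\vee$. Let $\lambda=\frac12h^\vee$, taken to be dominant. It is integral, and $-w_0\lambda=\lambda$. We assume $\delta\lambda=\lambda$, which holds whenever there is an Arthur parameter extending $\varphi$.

Let $I$ be the maximal ideal of infinitesimal character $\lambda$, and put $\cA=U/I$. Then $\cA$ has associated variety $\overline\OO$, where $\OO$ is the Barbasch--Vogan dual of $\OO^\vee$ \cite{BV}, and it has multiplicity one \cite{LMBM}.

Let $\pi$ be an irreducible $(\fg,K)$-module killed by $I$. Its associated variety is a union of closures of $K$-orbits on $\OO\cap\fp^*$ \cite{V91}. We have $\pi=M(\lambda)$ for a unique irreducible $\cM$, the minimal extension of a rank one local system $\cL$ on a $K$-orbit $Q\subset\cB$. Put $\ell(\pi)=\dim Q$. The aim of this section is the following.

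\begin{prop}\label{prop:parity}
Let $\pi_1,\pi_2$ be irreducible unitary $(\fg,K)$-modules killed by $I$, with the same central character. If their associated varieties share a point $e\in\OO$, then $\ell(\pi_1)\equiv\ell(\pi_2)\pmod 2$.
\end{prop}

Pull back to the simply connected cover and take an irreducible summand whose associated variety contains $e$. This preserves the hypotheses and the value of $\ell$, so we assume in this section that $G$ is simply connected. Then $K$ is connected, and the component groups of its stabilizers on $\cB$ are elementary abelian $2$-groups.

Let $\pi$ be as in the proposition. Since $\pi$ is Hermitian with real infinitesimal character, it extends to $K\times\langle\theta\rangle$. Fix an action of $\theta$ on $L=L_\lambda$, so that $\cM$ becomes $\theta$-equivariant. Choose $x\in Q$ and $k\in K$ with $k\theta x=x$. Let $\nu(\pi)=\pm1$ be the scalar by which $k^2=(k\theta)^2$ acts on $\cL_x$. It does not depend on $k$, and $\theta$ multiplies the self-duality of $\cM$ by $\nu(\pi)$.

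\begin{lemma}\label{lem:nu}
The sign $\nu(\pi)$ depends only on the central character of $\pi$.
\end{lemma}

\begin{proof}
If $\theta=\Ad(g)$ is inner, take $k=g^{-1}$, whose square is central. For $SL_m(\mathbb H)$ and $E_{6(-26)}$ the stabilizers are connected, so $\nu=1$. Three cases remain. In each of them $Q$ is $\theta$-stable, so it lies over an element $w$ fixed by $\delta$.

For $SL_m(\RR)$, the flag $x$ has an adapted basis $e_i$ with $(e_i,e_j)=\delta_{j,v(i)}$, for an involution $v$ commuting with $w_0$. The map $k(e_i)=c_ie_{vw_0(i)}$ takes $x$ to $\theta x$, and it is orthogonal when $c_ic_{v(i)}=1$. If $m$ is even, we can also arrange that $c_{w_0(i)}=-c_i$. Then $k^2=-1$, which forces $\det k=1$. If $m$ is odd, take all $c_i$ equal to $1$, or all equal to $-1$, so that $\det k=1$. Then $k^2=1$.

For $Spin(p,q)$ with $p,q$ odd, $\theta$ is conjugation by $s=\mathrm{diag}(1_p,-1_q)$. Choose a $\theta$-stable maximal torus fixing $x$, and let $E$ be the plane spanned by its two middle weight lines. Since $\delta(w)=w$, this plane is $s$-stable. The reflection $r$ in an anisotropic $s$-eigenvector of $E$ fixes $x$, and we may take for $k$ a lift of $\pm rs$. Then $k^2$ lies in the kernel $\{\pm1\}$ of $Spin\to SO$. If $s$ is scalar on $E$, this kernel lies in the identity component of the stabilizer, so it acts trivially on $\cL_x$. Otherwise take the eigenvector with eigenvalue $-1$, which gives $k^2=(-1)^{(q-1)/2}$. In either case $\nu(\pi)$ is the scalar by which the central element $(-1)^{(q-1)/2}$ acts on $\cL_x$.

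For split $E_6$, the Cartan subgroups are $(\RR^\times)^{6-2j}\times(\CC^\times)^j$ with $0\le j\le3$, and $(S^1)^2\times(\CC^\times)^2$. The last is connected, and gives $\nu=1$. The others have trivial Galois cohomology, so $Q$ is the only orbit over $w$. Write $\theta=\Ad(g)\delta$, with $\delta$ pinned and $g\in K\cap G^\delta$ an involution. Then $\theta$ induces the split form of $G^\delta=F_4$, for which every involution in $W^\delta$ has an orbit over it. Hence $Q$ contains a $\delta$-fixed point $x$. Taking $k=g$ gives $\nu=1$.
\end{proof}

Give $\cM$ its Hodge filtration, of weight $\ell(\pi)$, and put $\cF=\gr\cM$. Give $\pi$ the induced filtration. We use the following theorems of Davis and Vilonen \cite{DV}, which apply because $\lambda$ is dominant.
\begin{itemize}
\item[(H1)] $\cF\otimes L$ has no higher cohomology, and its module of sections is $\gr\pi$.
\item[(H2)] The filtration on $\cM\otimes L$ is generated by global sections.
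\item[(H3)] Since $\pi$ is unitary, $\theta$ acts on $\gr_p\pi$ by $\pm(-1)^p$, with a sign independent of $p$.
\end{itemize}
Let $\sigma$ be the product of $\theta$ and the dilation by $-1$. It acts trivially on $\fp^*$. For an equivariant sheaf $\cG$ on $T^*\cB$ supported over $\overline\OO\cap\fp^*$, let $s(\cG)$ be the trace of $\sigma$ on the isotropy representation at $e$ of its derived pushforward to $\fg^*$. By (H1) and (H3),
\begin{equation}\label{eq:definite}
s(\cF\otimes L)=\pm\dim\pi_e\neq0.
\end{equation}

\begin{lemma}\label{lem:factor}
For each equivariant line bundle $L'$ on $\cB$, the ratio $s(\cF\otimes L')/s(\cF\otimes L)$ is independent of $\pi$.
\end{lemma}

\begin{proof}
Let $\cD_\lambda$ be the sheaf of differential operators on $L$. Let $\cQ$ be the quotient of $\cD_\lambda\otimes_U\cA$ by its largest submodule without global sections, with the filtration generated by $1$. It is an irreducible $(\cD_\lambda,\cA)$-bimodule whose space of sections is $\cA$.

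The global sections functor is exact, and $\cM\otimes L$ is irreducible with nonzero sections. So the map $\cD_\lambda\otimes_U\pi\to\cM\otimes L$ factors through $\cQ\otimes_\cA\pi$. By (H2), we obtain a $\sigma$-equivariant surjection
\begin{equation}\label{eq:surjection}
\gr\cQ\otimes_{\gr\cA}\gr\pi\longrightarrow\cF\otimes L.
\end{equation}

Since $\gr\cQ$ is $G$-equivariant, it is flat over $\OO$. Twist \eqref{eq:surjection} by $L_\mu L^{-1}$ and take Euler characteristics over the generic point of $K\cdot e$. The source gives $\dim\pi_e$ times the multiplicity of the translate of $\cA$ to $\mu$. The target gives $\dim M(\mu)_e$. Both are multiples of the Goldie rank polynomial of the translates of $I$ \cite{Jo,Ch}, and they have the same nonzero value at $\mu=\lambda$. So they are equal.

A surjection of sheaves with the same Hilbert polynomial is an isomorphism, so \eqref{eq:surjection} is an isomorphism over $K\cdot e$. The ratio in question is therefore the trace of $\sigma$ on the Euler characteristic of $\gr\cQ\otimes L'L^{-1}$ along the Springer fiber of $e$.
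\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:parity}]
The polarization identifies the dual of the Hodge module $\cM$ with the Tate twist $\cM(\ell(\pi))$. Moreover, $\gr$ takes this duality to Grothendieck duality \cite{Sa}; this compatibility is also exploited in \cite{DMB}. The Tate twist shifts the grading by $\ell(\pi)$.

Put $L'=L^{-1}\otimes\omega_\cB$. It follows that the Grothendieck dual of $\cF\otimes L$ is $\cF\otimes L'$, up to fixed shifts, with the action of $\sigma$ multiplied by $(-1)^{\ell(\pi)}\nu(\pi)$. Duality commutes with pushforward. It changes $s$ only by a fixed sign, because $\sigma$ acts trivially on $K\cdot e$. Hence
$$s(\cF\otimes L')=c\,(-1)^{\ell(\pi)}\nu(\pi)\,s(\cF\otimes L),$$
where $c=\pm1$ is independent of $\pi$. By \eqref{eq:definite} and Lemma \ref{lem:factor}, the product $(-1)^{\ell(\pi)}\nu(\pi)$ is independent of $\pi$. Now apply Lemma \ref{lem:nu}.
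\end{proof}

\section{Arthur packets}\label{sec:packets}

A unipotent Arthur parameter $\psi$ extending $\varphi$ is given by an involution $\psi(j)\in{}^LG\setminus G^\vee$ centralizing $\varphi$. Put $\theta^\vee=\Ad(\psi(j)e^{\pi i\lambda})$, so that $\theta^\vee e^\vee=-e^\vee$. Let $K^\vee$ be its fixed group, and $\iota_\psi$ the corresponding involution of $\fg^\vee\times\fg^\vee$. We use the notation of Section \ref{sec:restriction} for $(G^\vee,\theta^\vee)$, decorated with $\vee$. The map $w\mapsto w^\vee=ww_0$ takes $\bI$ onto $\bI^\vee$.

Let $p:\cB^\vee\to\cP^\vee$ be the projection to the partial flag variety defined by $\lambda$. Since $\OO^\vee$ is even, the moment map $T^*\cP^\vee\to\overline{\OO^\vee}$ is birational. So we may view $e^\vee$ as a point of $T^*\cP^\vee$. Its $K^\vee$-orbit is dense in the conormal bundle of a closed orbit $S_\psi\subset\cP^\vee$. The ring $D$ of global differential operators on $\cP^\vee$ is a primitive quotient of $U(\fg^\vee)$ of multiplicity one. We identify $\cD$-modules on $\cP^\vee$ with $D$-modules, and $\cD$-modules on $\cP^\vee\times\cP^\vee$ with $D$-bimodules.

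The pair $(\theta,\theta^\vee)$ determines a block, in the sense of \cite{AdC}, of irreducible $\cD$-modules $\cM$ on $\cB$. Vogan duality matches them with irreducible $\cD$-modules $\cM^\vee$ on $\cB^\vee$, equivariant for a finite cover of $K^\vee$. We use the following properties; see \cite{V82}, \cite[\S10]{AdC} and \cite[Chapters 1, 17, 20, 27]{ABV}.
\begin{itemize}
\item[(D1)] The block is indexed by the pairs $(Q,Q^\vee)$ of orbits lying over $w$ and $w^\vee$, for $w\in\bI$. The modules $\cM$ and $\cM^\vee$ extend rank one local systems on $Q$ and $Q^\vee$. The sum $\sum(-1)^{\dim Q}[\cM]\otimes[\cM^\vee]$ is unchanged if all irreducible modules are replaced by standard ones.
\item[(D2)] $\pi=M(\lambda)$ is nonzero exactly when $\cM^\vee$ is the pullback of a module $\pi^\vee$ on $\cP^\vee$.
\item[(D3)] If $e^\vee$ is in the moment map image of the characteristic variety of $\cM^\vee$, then $\cM$ lies over $\overline\OO$.
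\item[(D4)] For each virtual Harish-Chandra $D$-bimodule $h$ there is a linear combination $\vartheta_h$ of projective functors, independent of the block, with
$$\sum(-1)^{\ell(\pi)}\vartheta_h\pi\otimes\pi^\vee=\sum(-1)^{\ell(\pi)}\pi\otimes(h\otimes^L_D\pi^\vee).$$
\end{itemize}
Properties (D2)--(D4) also hold for the complex group, with the same $\vartheta_h$, where $\cN_w$ is matched with $\cN^\vee_{w^\vee}$. For a subset $\bU\subset W$, this matches the irreducible $\cA$-bimodules $X_w=X_w(\lambda)$ with the irreducible $D$-bimodules $B_w$ of full support. It matches $\cA$ with $D$.

By definition, $m_\psi(\pi)=\dim\pi^\vee_{e^\vee}$, and $\Pi_\psi$ is the set of $\pi$ for which this number is nonzero. The members of $\Pi_\psi$ are killed by $I$ and share a central character. Every special unipotent representation lies in some $\Pi_\psi$, and $\Pi_\psi$ is nonempty for the quasisplit form \cite[Chapters 22, 27]{ABV}. All members of $\Pi_\psi$ are unitary, by the work of many authors; see \cite{AIMV}.

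Let $Z_\psi$ be the stabilizer of $e^\vee$ in the cover of $K^\vee$. For $b\in Z_\psi$ put
$$\eta(b)=\sum_{\pi\in\Pi_\psi}(-1)^{\ell(\pi)}\tr(b,\pi^\vee_{e^\vee})\,\pi .$$
Up to sign, $\eta(1)$ is the stable character of the packet. Proposition \ref{prop:parity} gives
\begin{equation}\label{eq:nocancel}
|\dim\eta(1)_e|=\sum_{\pi\in\Pi_\psi}m_\psi(\pi)\dim\pi_e\qquad(e\in\OO\cap\fp^*).
\end{equation}

Let $\Gamma$ and $\Gamma^\vee$ be the groups attached to $\cA$ and $D$ by Lemma \ref{lem:tensor}. They are Lusztig's canonical quotients \cite{LO,MBMY}, although the proofs will not use this. For $w\in\bU$, let $\chi_w$ and $\chi_w^\vee$ be the irreducible characters afforded by $X_w$ and $B_w$. All of them are real.

The group generated by the diagonal $G_{ad}$ and $\iota$ depends only on the inner class of $\theta$. Let $\widetilde\Gamma$ be the stabilizer of $(e,-e)$ in this group, modulo the kernel of the map from the stabilizer in $G_{ad}$ to $\Gamma$. If $e\in\fp^*$, then $\iota$ fixes $(e,-e)$. So each $K$-orbit $\OO_K\subset\OO\cap\fp^*$ determines a conjugacy class $\iota(\OO_K)$ in $\widetilde\Gamma\setminus\Gamma$. In the same way, $\iota_\psi$ determines a class in $\widetilde\Gamma^\vee\setminus\Gamma^\vee$.

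\begin{theorem}\label{thm:main}
There is a bijection between the conjugacy classes of $\Gamma$ and $\Gamma^\vee$ which identifies $\chi_w$ with $\chi_w^\vee$ for all $w\in\bU$. There are also central elements $a_*\in\widetilde\Gamma\setminus\Gamma$ and $b_*\in\widetilde\Gamma^\vee\setminus\Gamma^\vee$, depending only on $\varphi$ and the inner class, with the following property. Put
$$\gamma(\OO_K)=\iota(\OO_K)\,a_*^{-1},\qquad\gamma(\psi)=\iota_\psi b_*^{-1}.$$
Then \eqref{eq:main} holds for every real form in the inner class and every $\psi$.
\end{theorem}

For the split inner class, $b_*$ comes from the parameter which is trivial on the Weil group, and $\gamma(\psi)$ is simply the image of $\psi(j)$ in the canonical quotient. The element $a_*$ is then the class of any open $K$-orbit in the associated variety of the spherical member of that packet.

We prepare the proof with three lemmas.

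\begin{lemma}\label{lem:signed}
For $w\in\bU\cap\bI$ there are extensions $\tilde\chi_w$ and $\tilde\chi_w^\vee$ of $\chi_w$ and $\chi_w^\vee$ to $\widetilde\Gamma$ and $\widetilde\Gamma^\vee$, depending only on $\fg$, $\varphi$ and the inner class, such that
\begin{equation}\label{eq:signed}
\dim\eta(1)_e=\pm\sum_{w\in\bU\cap\bI}\tilde\chi_w(\iota(\OO_K))\,\tilde\chi^\vee_w(\iota_\psi)\qquad(e\in\OO_K).
\end{equation}
The sign does not depend on $\OO_K$.
\end{lemma}

\begin{proof}
Let $\kappa(w)$ be $-1$ raised to the rank of $w$ in the Bruhat order on $\bI$. The dimension of a $K$-orbit over $w$ differs from this rank by a constant, and similarly on the dual side \cite{RS}. Apply $\chi\otimes\chi$ to (D1). Then use the inversion formula of Lusztig \cite[\S7]{Lu},
$$\sum_{t\in\bI}\kappa(t)P^\sigma_{y,t}P^\sigma_{ww_0,tw_0}=\kappa(y)\delta_{y,w}.$$
The result is
\begin{equation}\label{eq:kernel}
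\sum(-1)^{\dim Q}\chi(\cM)\otimes\chi(\cM^\vee)=\pm\sum_{w\in\bI}\kappa(w)\,1_w\otimes1^\vee_{w^\vee}=\pm\sum_{w\in\bI}\kappa(w)\,f_w\otimes f^\vee_{w^\vee}.
\end{equation}

For a constructible function $f$ on $\cP^\vee$, let $m(f)$ be the coefficient in $\Ch(f)$ of the conormal bundle of $S_\psi$. For $f$ on $\cB^\vee$, put $\phi(f)=m(p_!f)/|W_\lambda|$. Then $\phi(p^*f)=m(f)$. Also, $\phi(f)\ne0$ only if $e^\vee$ is in the moment map image of the support of $\Ch(f)$.

Apply $\phi$ to the second factor of \eqref{eq:kernel}. This gives $\chi(\cM_\psi)=\pm f_{\cN_\psi}$, where
$$\cM_\psi=\sum(-1)^{\dim Q}\phi(\chi(\cM^\vee))\,\cM,\qquad \cN_\psi=\sum_{w\in\bI}(-1)^{\ell(w)}\kappa(w)\,\phi(f^\vee_{w^\vee})\,\cN_w.$$
By (D3), $\cM_\psi$ lies over $\overline\OO$. So does $\cN_\psi$, because Proposition \ref{prop:lefschetz} shows that $\Ch(f^\vee_{w^\vee})$ is supported in the characteristic variety of $\cN^\vee_{w^\vee}$. By (D2), $M_\psi(\lambda)=\pm\eta(1)$. Theorem \ref{thm:restriction} now yields
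$$\dim\eta(1)_e=\pm\sum_{w}(-1)^{\ell(w)}\kappa(w)\,\phi(f^\vee_{w^\vee})\,\tr(\iota,X_w(\lambda)_e).$$

By (D2), a nonzero term has $\cN^\vee_{w^\vee}$ pulled back from an irreducible module $\cN$ on $\cP^\vee\times\cP^\vee$. Then $\phi(f^\vee_{w^\vee})$ equals $m(f_\cN)$, up to a sign depending only on $w$. Near $(e^\vee,-e^\vee)$, the characteristic variety of $\cN$ lies in the conormal bundle of the diagonal. This bundle is smooth, and its fixed locus has codimension $\dim\cP^\vee$. So Proposition \ref{prop:lefschetz} and \eqref{eq:rank} give
$$m(f_\cN)=\pm\tr(\iota_\psi,\cN_{(e^\vee,-e^\vee)}).$$
This vanishes unless $w\in\bU$.

For $w\in\bU\cap\bI$, define $\tilde\chi_w^\vee$ by dividing this isotropy representation by the one-dimensional one for the diagonal. The division changes each trace by a sign depending only on $\psi$. Define $\tilde\chi_w$ by the action on $(X_w)_e$, twisted so as to absorb the signs which depend on $w$. Changing $\theta$ within the inner class can alter the equivariant structure on $L_\lambda\boxtimes\theta^*L_\lambda$, but only by a sign independent of $w$.
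\end{proof}

\begin{lemma}\label{lem:classes}
There is a bijection between the conjugacy classes of $\Gamma$ and $\Gamma^\vee$ identifying each $\chi_w$ with $\chi_w^\vee$. If $k\in K_e$, $b\in Z_\psi$ and $\tr(k,\eta(b)_e)\neq0$, then the images of $k$ and $b$ correspond under this bijection.
\end{lemma}

\begin{proof}
For $h$ as in (D4), define class functions on $\Gamma^\vee$ and $\Gamma$ by
$$h(b)=\tr(b,h_{e^\vee}),\qquad c_h(a)=\tr(a,(\vartheta_h\cA)_e).$$
The functions $h$ separate the classes of $\Gamma^\vee$. By (D4) and Lemma \ref{lem:tensor}(ii), we have $\vartheta_h\eta(b)=h(b)\eta(b)$. A projective functor acts on $\cA$-modules by $\vartheta M=\vartheta\cA\otimes_\cA M$. So a second use of Lemma \ref{lem:tensor}(ii) gives
\begin{equation}\label{eq:eigen}
\bigl(c_h(k)-h(b)\bigr)\tr(k,\eta(b)_e)=0.
\end{equation}
By \eqref{eq:nocancel}, $\dim\eta(1)_e\ne0$ for some $e$ when $G_\RR$ is quasisplit. Hence $c_h(1)=h(1)$.

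Apply the same reasoning to the complex group. It shows that the nonzero class function
$$\xi_b=\sum_{w\in\bU}(-1)^{\ell(w)}\chi_w^\vee(b)\,\chi_w$$
on $\Gamma$ is supported where $c_h=h(b)$ for all $h$. These supports are disjoint for distinct classes $b$, and both groups have $|\bU|$ classes. So $\xi_b$ is supported on a single class $a(b)$, the map $b\mapsto a(b)$ is bijective, and $a(1)=1$.

Thus $(-1)^{\ell(w)}\chi_w^\vee(b)$ is proportional to $\chi_w(a(b))$ as a function of $w$. The pair $(\cA,D)$ shows that the constant of proportionality is a sign independent of $b$. Taking $b=1$ shows that $(-1)^{\ell(w)}$ is constant on $\bU$. Therefore $\chi_w^\vee(b)=\chi_w(a(b))$. The last assertion follows from \eqref{eq:eigen}.
\end{proof}

\begin{lemma}\label{lem:base}
Suppose $\Gamma^\vee\ne1$. After replacing $G$ by an isogenous group, there is a parameter $\psi_*$ whose centralizer $R\subset G^\vee$ surjects onto $\Gamma^\vee$ and has the following property. If a virtual character of $R$ vanishes outside the kernel of $R\to\Gamma^\vee$, then its degree is divisible by $|\Gamma^\vee|$.
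\end{lemma}

\begin{proof}
Let $\Sigma\subset R$ be a finite subgroup which is abelian or maps injectively to $\Gamma^\vee$. By orthogonality of characters on $\Sigma$, the degree is divisible by the order of the image of $\Sigma$.

In type $A$ the group $\Gamma^\vee$ is trivial. In the other classical types, take $G^\vee=SO_m$ or $Sp_{2m}$. The centralizer of $\varphi$ in $O_m$ or $Sp_{2m}$ is a product of orthogonal and symplectic groups. Let $\Sigma$ consist of the diagonal sign matrices in the orthogonal factors which lie in $G^\vee$. It surjects onto $\Gamma^\vee$. Take $\psi_*(j)$ to centralize $G^\vee$, or, if ${}^LG=O_m$, to be such a sign matrix of determinant $-1$.

In the exceptional types take $G^\vee$ adjoint. If ${}^LG$ is a direct product, again take $\psi_*(j)$ to centralize $G^\vee$. Otherwise $G^\vee=E_6$, and $\OO^\vee$ is $A_2$, $D_4(a_1)$ or $E_6(a_3)$. These orbits meet $F_4$ in $A_2$, $F_4(a_3)$ and $F_4(a_2)$, whose centralizers surject onto the component groups in $E_6$ (see \cite{LT}). Take $\psi_*(j)$ to be the involution fixing $F_4$.

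In all the exceptional cases, either $R=\Gamma^\vee$ is $S_4$ or $S_5$, or the Sylow subgroups of $\Gamma^\vee$ are cyclic. In the latter case each of them is the image of a finite cyclic subgroup of $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The first assertion is Lemma \ref{lem:classes}. If $\Gamma=1$, the rest follows from \eqref{eq:nocancel} and \eqref{eq:signed}.

Otherwise we must determine the sum in \eqref{eq:signed}. It does not depend on the isogeny class, so take $G$ and $\psi_*$ as in Lemma \ref{lem:base}, and let $b_*$ be the image of $\iota_{\psi_*}$. It is a central involution in $\widetilde\Gamma^\vee$, because it commutes with $R$. So every $B_w$ is stable under $\iota_{\psi_*}$, which means that $\bU\subset\bI$. Moreover $\tilde\chi_w^\vee(b_*)=\zeta_w\chi_w(1)$ for some signs $\zeta_w$.

Take $G_\RR$ quasisplit, so that the modules $\pi^\vee$ are equivariant for $K^\vee$ itself. Choose $e$ with $\dim\eta(1)_e\ne0$, and let $a_*=\iota(K\cdot e)$. The function $b\mapsto\dim\eta(b)_e$ is a virtual character of $R$. By Lemma \ref{lem:classes} it vanishes outside the kernel of $R\to\Gamma^\vee$. So Lemmas \ref{lem:signed} and \ref{lem:base} show that
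$$\sum_{w\in\bU}\zeta_w\,\chi_w(1)\,\tilde\chi_w(a_*)$$
is a nonzero multiple of $|\Gamma|=\sum_w\chi_w(1)^2$.

Since $|\tilde\chi_w(a_*)|\le\chi_w(1)$, there is a single sign $\epsilon$ such that $a_*$ acts by the scalar $\epsilon\zeta_w$ in the representation with character $\tilde\chi_w$, for every $w$. In particular $a_*$ is central. For any real form and any $\psi$, formula \eqref{eq:signed} now reads
\begin{equation}\label{eq:final}
\dim\eta(1)_e=\pm\sum_{w\in\bU}\chi_w(\gamma(\OO_K))\,\chi_w(\gamma(\psi)).
\end{equation}
The sum is $|Z_\Gamma(\gamma(\psi))|$ if the two classes agree, and zero otherwise. Together with \eqref{eq:nocancel}, this proves \eqref{eq:main}.
\end{proof}

\section{Members of a packet}\label{sec:consequences}

\begin{cor}\label{cor:packets}
The following hold for every real form and every $\psi$.
\begin{itemize}
\item[(i)] An orbit $\OO_K\subset\OO\cap\fp^*$ lies in the associated variety of a member of $\Pi_\psi$ if and only if $\gamma(\OO_K)=\gamma(\psi)$. In particular, $\Pi_\psi$ is empty exactly when there is no such orbit.
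\item[(ii)] All components of the associated variety of a special unipotent representation have the same class $\gamma$. Packets with different classes are disjoint.
\item[(iii)] The parity of $\ell(\pi)$ is constant on $\Pi_\psi$. Hence $\sum_\pi m_\psi(\pi)\pi$ is stable.
\item[(iv)] Consider the real nilpotent orbits corresponding, under the Kostant--Sekiguchi bijection, to the $\OO_K$ with $\gamma(\OO_K)=\gamma(\psi)$. The sum of the Fourier transforms of their canonical measures is a stable distribution.
\end{itemize}
\end{cor}

\begin{proof}
Parts (i) and (ii) follow from \eqref{eq:main}, in which all terms are nonnegative. The sign in \eqref{eq:final} is independent of $e$. By Proposition \ref{prop:parity}, it equals $(-1)^{\ell(\pi)}$ for each member $\pi$ with $\pi_e\neq0$. This gives (iii). By \cite{SV}, the distribution in (iv) is proportional to the leading term at the identity of the stable character in (iii).
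\end{proof}

Part (iii) is what Arthur's sign rule predicts, since $\varphi(-1)$ is central for an even orbit. Part (iv) gives a real counterpart of the stable combinations conjectured in \cite{As}.

Suppose now that $\gamma(\OO_K)=\gamma(\psi)$, and let $e\in\OO_K$. The groups $K_e$ and $Z_\psi$ map to the centralizers of this class in $\Gamma$ and in $\Gamma^\vee$. These centralizers have the same order $z$.

\begin{theorem}\label{thm:members}
Assume that both maps are onto the centralizers, and let $N$ be the kernel of $K_e\to\Gamma$. Then there is a character $\alpha$ of $N$ such that $\pi\mapsto\pi_e$ is a bijection
$$\{\pi\in\Pi_\psi\mid\pi_e\neq0\}\xrightarrow{\ \sim\ }\{\text{irreducible representations of $K_e$ on which $N$ acts by $\alpha$}\}.$$
Moreover, $m_\psi(\pi)=\dim\pi_e$ for each such $\pi$.
\end{theorem}

\begin{proof}
Consider the semisimple representation $\Omega=\bigoplus_{\pi\in\Pi_\psi}\pi_e\boxtimes\pi^\vee_{e^\vee}$ of $K_e\times Z_\psi$. By Theorem \ref{thm:main} it has dimension $z$. By Lemma \ref{lem:classes} and Corollary \ref{cor:packets}(iii), the character of its restriction to $K_e$ vanishes outside $N$, a subgroup of index $z$. So an irreducible representation $\xi$ of $K_e$ occurs in $\Omega$ with multiplicity
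$$[\Omega:\xi]=z^{-1}\dim\mathrm{Hom}_N(\xi,\Omega)\le\dim\xi.$$
Equality holds exactly when $N$ acts on $\xi$ and on $\Omega$ by one and the same character. The same bound holds for $Z_\psi$.

Let $\pi\in\Pi_\psi$ with $\pi_e\ne0$. Choose irreducible constituents $\xi$ of $\pi_e$ and $\tau$ of $\pi^\vee_{e^\vee}$. Then
$$\dim\pi_e\ge\dim\xi\ge[\Omega:\xi]\ge m_\psi(\pi)\ge\dim\tau\ge[\Omega:\tau]\ge\dim\pi_e.$$
So equality holds throughout. Thus $\pi_e=\xi$ is irreducible of dimension $m_\psi(\pi)$, it occurs in no other member, and $N$ acts on $\Omega$ by a character $\alpha$. The multiplicity formula then shows that every irreducible representation on which $N$ acts by $\alpha$ occurs.
\end{proof}

The target of this bijection is the set of irreducible projective representations of $Z_\Gamma(\gamma(\psi))$ for a fixed cocycle. So Theorem \ref{thm:members} is the analogue for real groups of the classification in \cite{BV}.

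Its hypothesis always holds for $Sp(2m,\RR)$ and $SO(p,q)$, where the relevant centralizers contain all diagonal sign matrices of the permitted determinant. It also holds for the self-dual orbits $G_2(a_1)$, $F_4(a_3)$ and $E_8(a_7)$, whose reductive centralizers are $\Gamma=S_3$, $S_4$ and $S_5$. In these three cases, each class of elements $\gamma$ with $\gamma^2=1$ corresponds to one parameter and one $K$-orbit, and the packet is indexed by the irreducible representations of $Z_\Gamma(\gamma)$. The packets have sizes $3,2$ for $G_2$, sizes $5,4,5$ for $F_4$, and sizes $7,6,5$ for $E_8$.

\end{document}
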